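\documentclass[11pt,reqno]{amsproc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\bq}{\begin{equation}}
\newcommand{\eq}{\end{equation}}
\newcommand{\R}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cU}{\mathcal U}
\newcommand{\jy}{\langle y\rangle}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{defi}[theo]{Definition}
\theoremstyle{definition}
\newtheorem{rema}[theo]{Remark}
\numberwithin{equation}{section}

\title{Stable finite time pinch off in a Hele-Shaw model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the lubrication model of a thin neck of fluid in a Hele-Shaw cell,
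\[
\p_th+\p_x(h\,\p_x^3h)=0,\qquad h(\pm1,t)=1,\qquad \p_x^2h(\pm1,t)=P .
\]
Constantin, Elgindi, Nguyen and Vicol showed that for $P\ge2$ positive solutions pinch off, in finite or infinite time. We prove that for every $P>0$ there is a nonempty open set of positive data for which pinch off occurs at a finite time $T$. No symmetry is imposed. The minimal thickness obeys
\[
\min_x h(x,t)\sim c\,\frac{(T-t)^2}{\log^4(T-t)},
\]
the velocity blows up, and the curvature develops a jump. We also determine the exact energy threshold for finite time pinch off.
\end{abstract}

\maketitle

\section{Introduction}

A thin neck of viscous fluid confined between two plates moves under the action of surface tension, and it may break. In the lubrication approximation of \cite{CDGKSZ93}, the half-width $h$ of the neck solves
\bq\label{eq}
\p_th+\p_x(h\,\p_x^3h)=0,\qquad x\in I=(-1,1),\quad t>0,
\eq
with prescribed width and pressure at the two ends,
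\bq\label{bc}
h(\pm1,t)=1,\qquad \p_x^2h(\pm1,t)=P>0 .
\eq
The velocity of the fluid is $\p_x^3h$ and its flux is $J=h\,\p_x^3h$. The question raised in \cite{CDGKSZ93} is whether a smooth positive solution can reach zero in finite time.

Dupont, Goldstein, Kadanoff and Zhou \cite{DGKZ93} observed such a singularity numerically and described it by matched asymptotics. In their picture the neck is locally asymmetric, it carries a flux which is nearly constant in space, and its width vanishes quadratically in time, up to logarithms. This and other scenarios were studied further in \cite{BBDK94,ABB96}. A symmetric self-similar scenario, with $\min h\approx (T-t)^{1.236}$, was computed in \cite{KB25,DDFBM26}.

Most rigorous results concern the equation with mobility $h^n$ in place of $h$. Positivity is preserved when $n\ge 7/2$ \cite{BF90,BBDK94,BBD95}. Finite time rupture under pressure forcing was proved for $n<1/2$ in \cite{BBD95}. Very recently, Hilder and Jansen \cite{HJ26} proved finite time rupture on the torus for all $0<n<1$. Their solutions are even, are stable under even perturbations, and have a minimum that decays linearly. The separation of scales on which their proof rests is lost at $n=1$. For $n=1$, Constantin, Elgindi, Nguyen and Vicol \cite{CENV18} proved that solutions of \eqref{eq}--\eqref{bc} stay regular while they are positive, and that for $P\ge2$ they all pinch off in finite or infinite time. To our knowledge, no positive solution of \eqref{eq}--\eqref{bc} was known to pinch off in finite time. In this paper we show that the scenario of \cite{DGKZ93} takes place for an open set of data, for every $P>0$.

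We denote
\[
\cA=\{h_0\in H^3(I):\ \min h_0>0,\ h_0 \text{ satisfies \eqref{bc}}\}.
\]
By \cite[Theorem 1.1]{CENV18}, each $h_0\in\cA$ generates a unique positive solution on a maximal interval $[0,T^*)$. For $T<T^*$ its norm in $L^\infty(0,T;H^3)\cap L^2(0,T;H^5)$ is bounded in terms of $P$, $T$, $\|h_0\|_{H^3}$ and $\inf_{I\times[0,T]}h$. If $T^*<\infty$, then $\inf_{I\times[0,T^*)}h=0$. We write $h_m(t)=\min_xh(x,t)$. The shape of the neck will be given by the solution $\Phi_\mu$ of
\bq\label{Phi}
\Phi\,\Phi'''=\mu,\qquad \Phi(0)=1,\quad \Phi'(0)=0,\quad \Phi''(0)=2 .
\eq

\begin{theo}[\bf Stable finite time pinch off]\label{main}
Let $P>0$ and $\eps>0$. Let $\phi\in H^1(I)$ be nonnegative, with $\phi(\pm1)=1$ and $\phi(x_0)=0$ for some $x_0\in I$. There exist a smooth $\bar h_0\in\cA$ with $\|\bar h_0-\phi\|_{H^1}<\eps$, and $\eps'>0$, such that for every $h_0\in\cA$ with $\|h_0-\bar h_0\|_{H^1}<\eps'$ the solution pinches off at a time $T=T^*<\eps$. Moreover, there are positive constants $c_1,c_2,\bar a,\bar\mu,\alpha_\pm$, depending on $h_0$, for which the following holds as $t\to T$.
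\begin{enumerate}
\item The curvature $\p_x^2h$ stays bounded, and
\bq\label{rate}
h_m(t)=(c_1+o(1))\frac{(T-t)^2}{\log^4(T-t)},\qquad
\|\p_x^3h(t)\|_{L^\infty}=(c_2+o(1))\frac{\log^2(T-t)}{T-t}.
\eq
\item The minimum is attained at a single point $x_m(t)$, and
\[
\frac1{h_m(t)}\,h\Big(x_m(t)+y\sqrt{h_m(t)/\bar a},\,t\Big)\to\Phi_{\bar\mu}(y)\quad\text{in }C^4_{loc}(\R).
\]
\item $h(t)$ converges uniformly to a function $h(T)$ with exactly one zero $x_*$. We have $|x_*-x_0|<\eps$, $\alpha_-<\alpha_+$, and
\[
h(x,T)=(\alpha_\pm+o(1))(x-x_*)^2\quad\text{as }x\to x_*^\pm .
\]
\end{enumerate}
\end{theo}

The energy
\[
E(h)=\frac12\int_I|\p_xh|^2dx+P\int_Ih\,dx
\]
is nonincreasing along solutions. Let $h_P$ be its minimizer among nonnegative functions equal to $1$ at $\pm1$. For $P<2$ we have $h_P=\frac P2(x^2-1)+1$, and $h_P$ attracts a small $H^1$ neighborhood, while for $P\ge2$ we have $h_P(0)=0$ \cite{CENV18}. Theorem \ref{main} leads to the sharp form of this stability result. Let $\cU$ be the interior, in $\cA$ with the $H^1$ topology, of the set of data with $T^*<\infty$.

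\begin{theo}[\bf Energy threshold]\label{threshold}
Set $E_*=E(h_P)+\big(\max\{1-\frac P2,0\}\big)^2$.

{\bf Part 1.} If $P<2$, $h_0\in\cA$ and $E(h_0)<E_*$, then $T^*=\infty$, $\inf_{I\times\R^+}h>0$, and $h(t)\to h_P$ exponentially in $H^1(I)$.

{\bf Part 2.} For every $P>0$ we have $\inf_{\cU}E=E_*$. If $P\ge2$, then $h_P$ lies in the $H^1$ closure of $\cU$, and every solution with $T^*=\infty$ satisfies $\liminf_{t\to\infty}\operatorname{dist}_{H^1}(h(t),\cU)=0$.
\end{theo}

\begin{rema}
In our solutions $\bar\mu$, and hence the jump $\alpha_+-\alpha_-$, is small. We do not treat the particular data simulated in \cite{DGKZ93}. We also do not decide whether, for $P>2$, some other solutions pinch off only at infinite time, as is argued in \cite{CDGKSZ93}.
\end{rema}

The mechanism is the following. Seen from a distance $L$, a steady neck of length $\ell$ which carries a nonzero flux looks like two half-parabolas with different curvatures. They overlap by an amount comparable to $\ell\log(L/\ell)$. We choose data for which the outer flow pulls the two parabolas apart. The overlap cannot become negative, so $\ell$ has to reach zero.

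The main difficulty is to show that the solution stays close to the family of steady necks (Section \ref{s:steady}) however thin it becomes. We do this in Section \ref{s:apriori}, by rescaling and by the two Liouville theorems of Section \ref{s:linear}. This way of proving a priori bounds is classical \cite{GS81,Sim97}, and we take from \cite{CENV18} the use of the flux as an unknown in $L^2(dx/h)$. In Section \ref{s:flux} we derive a nonlocal equation for the flux through the neck, from which \eqref{rate} follows. A similar equation, with the same length scale $(T-t)/\log^2(T-t)$, governs blow up in the harmonic map heat flow; see \cite{DPW20}, and \cite{BHK03,RS13} for the rate.

We use the standard $L^p$ and Schauder estimates for parabolic equations \cite{Sol65}. They show that positive solutions are smooth for $t>0$, and up to $t=0$ if $h_0$ is smooth and is a quadratic polynomial near $\pm1$. The function $u=\p_th$ solves
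\bq\label{lin}
\p_tu+\p_x(h\,\p_x^3u+u\,\p_x^3h)=0,
\eq
and for this equation we need the local $L^p$ estimate in the following form.

\smallskip
\noindent{\bf (P)} {\it Suppose that on a space-time rectangle $h$ is bounded below by a positive constant, bounded in $C^4_x$, and Lipschitz in $t$. Let $u$ solve \eqref{lin} with a right-hand side $f$. On a smaller rectangle with the same final time, $\|u\|_{L^\infty}+\|f\|_{L^\infty}$ controls the $W^{4,1}_p$ norm of $u$ for every $p<\infty$. In particular it controls the $C^{1/2}_t$ norm of $u$, and H\"older norms of $\p_x^iu$ for $i\le3$. The smaller rectangle may reach $x=\pm1$ if $u=\p_x^2u=0$ there.}
\smallskip

By extending $u$ and $h$ to earlier times as constants, we may apply (P) up to the initial time when the initial value of $u$ is bounded in $C^4$. Throughout the paper $\jy=(1+y^2)^{1/2}$, the notation $A\asymp B$ means $C^{-1}B\le A\le CB$, and
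\[
\gamma=\frac9{10},\qquad\beta=\frac{1+\gamma}2=\frac{19}{20}.
\]

\section{Steady necks}\label{s:steady}

\begin{lemm}\label{l:profile}
There is $\mu_1>0$ such that for $|\mu|\le\mu_1$ the function $\Phi=\Phi_\mu$ is defined on $\R$, and
\bq\label{Phi1}
\Phi=(1+O(\mu))(1+y^2),\qquad\Phi''=2+O(\mu),\qquad|\Phi^{(i)}|\le C_i\jy^{2-i}.
\eq
The functions $A_\pm(\mu)=1+\frac\mu2\int_0^{\pm\infty}\Phi^{-1}dy$ are $C^1$, with $A_\pm'=\pm\frac\pi4+O(\mu)$. For $\pm y\ge0$,
\bq\label{Phi2}
|\Phi''-2A_\pm|\le\frac{C|\mu|}{\jy},\qquad|\Phi-1-A_\pm y^2|\le C|\mu y|\log(2+|y|),\qquad|\p_\mu\Phi''-2A_\pm'|\le\frac C{\jy},
\eq
and $Z=2\Phi-y\Phi'$ satisfies
\bq\label{Z}
Z'=-\frac\mu{A_\pm}\log\jy+O(1),\qquad Z=-\frac\mu{A_\pm}y\log\jy+O(\jy).
\eq
\end{lemm}

\begin{proof}
On an interval around $0$ where $\Phi\ge\frac12(1+y^2)$ we have $|\Phi''-2|\le\pi|\mu|$, which improves this lower bound. This gives global existence and \eqref{Phi1}, the higher derivatives being obtained from $\Phi'''=\mu/\Phi$. The first two bounds in \eqref{Phi2} follow by integration.

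The function $W=\p_\mu\Phi$ solves $W'''=\Phi^{-1}-\mu W\Phi^{-2}$ with zero data at $0$. On every bounded interval around $0$ we get $\sup|W''|\le C+C|\mu|\sup|W''|$. Thus $W''$ is bounded and $W'''=(1+O(\mu))/(1+y^2)$. This gives the statements on $A'_\pm$ and $\p_\mu\Phi''$. Finally, \eqref{Z} follows from $Z''=-\mu y/\Phi$ and \eqref{Phi2}.
\end{proof}

We take $\mu_1$ so small that $(A_+/A_-)'>0$. In particular $A_+>A_-$ for $\mu>0$. The absolute constant $\mu_1$ will be decreased again in Lemma \ref{l:neck} and Proposition \ref{p:res}. We then set
\[
\mu_*=\mu_1/2,\qquad\cK=[\tfrac12,2]\times[\tfrac12\mu_*,2\mu_*].
\]
For $\theta=(a,\mu,\xi,\ell)$ with $(a,\mu)\in\cK$, $\xi\in\R$ and $\ell>0$ we define
\[
H_\theta(x)=a\ell^2\Phi_\mu\Big(\frac{x-\xi}\ell\Big),\qquad q=H_\theta H_\theta'''=a^2\mu\ell,\qquad\rho=\ell+|x-\xi| .
\]
These are steady solutions of \eqref{eq} with flux $q$. They satisfy $H_\theta\asymp\rho^2$ and $|H_\theta^{(i)}|\le C_i\rho^{2-i}$. The family extends continuously to $\ell=0$ by $H_\theta=aA_\pm(\mu)(x-\xi)^2$ for $\pm(x-\xi)\ge0$.

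The next lemma recovers $\theta$ from the values of $H_\theta$ away from the neck. For the flux it gains a logarithm. Let $\Omega=\{\frac12\le|x|\le1\}$ and $\sigma(\ell)=\ell\log(1/\ell)$.

\begin{lemm}\label{l:param}
There exist $\eta\in(0,\frac14]$ and $C$ such that, if $|\xi_i|\le\eta$ and $0<\ell_i\le\eta$ for $i=1,2$, then
\begin{align}
|(a,\mu)_1-(a,\mu)_2|+|\xi_1-\xi_2|+|\sigma(\ell_1)-\sigma(\ell_2)|&\le C\|H_{\theta_1}-H_{\theta_2}\|_{C(\Omega)},\label{par1}\\
|q_1-q_2|\,\log\frac1{\max(\ell_1,\ell_2)}&\le C\|H_{\theta_1}-H_{\theta_2}\|_{C(\Omega)}.\label{par2}
\end{align}
\end{lemm}

\begin{proof}
We use $(a,\mu,\xi,\sigma)$ as coordinates on the set where $|\xi|\le\frac14$ and $0\le\ell\le\frac14$. The partial derivatives of $H_\theta$ are $\ell^2\Phi$, $a\ell^2\p_\mu\Phi$, $-a\ell\Phi'$ and $a\ell Z/(\log(1/\ell)-1)$, evaluated at $(x-\xi)/\ell$. By \eqref{Phi2} and \eqref{Z} they converge uniformly on $\Omega$ as $\ell\to0$. So the map $(a,\mu,\xi,\sigma)\mapsto H_\theta\in C(\Omega)$ is $C^1$ up to $\sigma=0$. At $\xi=\sigma=0$ its partial derivatives are
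\[
A_\pm x^2,\qquad aA_\pm'x^2,\qquad-2aA_\pm x,\qquad-\frac{a\mu}{A_\pm}x\qquad(\pm x>0).
\]
They are linearly independent, since $(A_+/A_-)'\ne0$ and $A_+\ne A_-$.

Suppose that \eqref{par1} fails, with constants tending to infinity, along pairs for which $\xi_i,\ell_i\to0$. The map $(a,\mu)\mapsto(aA_+,aA_-)$ is injective, so along a subsequence $\theta_1$ and $\theta_2$ have the same limit. This contradicts the injectivity of the differential at that limit. The bound \eqref{par2} follows from \eqref{par1} and $\sigma'(\ell)=\log(1/\ell)-1$.
\end{proof}

If a positive function $h$ has $h'(\xi)=0$ and $h''(\xi)>0$, its \emph{parameters} at $\xi$ are $\theta=(a,\mu,\xi,\ell)$, where
\[
a=\tfrac12h''(\xi),\qquad\ell=(h(\xi)/a)^{1/2},\qquad\mu=\ell h'''(\xi)/a .
\]
With this choice $h-H_\theta$ vanishes at $\xi$ together with its first three derivatives.

\begin{defi}[\bf Neck]
A smooth positive function $h$ on an interval $U$ is an $M$-neck if it has a nondegenerate local minimum $\xi\in U$ with $(a,\mu)\in\cK$, and if
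\[
|(hh''')'|\le Mh^{\gamma/2}\quad\text{and}\quad M\rho^\gamma\le\eps_0\quad\text{on }U.
\]
Here $\eps_0$ is a small absolute constant, fixed in the next lemma.
\end{defi}

Equation \eqref{eq} is invariant under $h\mapsto r^{-2}h(x_1+rx,t_1+r^2t)$. This rescaling preserves $(a,\mu)$ and turns an $M$-neck into an $Mr^\gamma$-neck.

\begin{lemm}\label{l:neck}
If $\eps_0$ and $\mu_1$ are small, every $M$-neck satisfies on $U$
\bq\label{neck}
h\asymp\rho^2,\qquad h''\ge\tfrac12,\qquad|\p_x^i(h-H_\theta)|\le CM\rho^{2+\gamma-i}\quad(0\le i\le4).
\eq
\end{lemm}

\begin{proof}
Let $v=h-H_\theta$ and $J=hh'''$, so that $J(\xi)=q$. Consider a compact interval around $\xi$ on which $|v|\le\frac12H_\theta$, and let $S$ be the supremum of $\rho^{1-\gamma}|v'''|$ there. Then $|v^{(i)}|\le CS\rho^{2+\gamma-i}$ for $i\le3$, and $|J-q|\le CM\rho^{1+\gamma}$. Since
\[
v'''=\frac{J-q}h-\frac{qv}{hH_\theta},\qquad q\le4\mu\rho,
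\]
we obtain $S\le CM+C\mu_1S$ with $C$ absolute. Hence $S\le CM$, and $|v|\le C\eps_0H_\theta\le\frac14H_\theta$. By continuity these bounds hold on all of $U$. The case $i=4$ follows from $h''''=(J'-h'h''')/h$.
\end{proof}

\section{A linear problem}\label{s:linear}

In this section we study \eqref{lin} around a steady neck, first with $\ell>0$ and then with $\ell=0$.

\begin{theo}[\bf Liouville theorem for a steady neck]\label{t:inner}
Let $0<\mu\le\mu_1$ and $\Phi=\Phi_\mu$. Let $u$ be a smooth solution of
\[
\p_tu+\p_y(\Phi\,\p_y^3u+\Phi'''u)=0\quad\text{on }\R\times(-\infty,0]
\]
with $|u|\le C\jy^\gamma$. Then $u=0$.
\end{theo}

\begin{theo}[\bf Liouville theorem for a half-parabola]\label{t:outer}
Let $A>0$. Let $w$ be a smooth solution of $\p_tw+Ay^2\p_y^4w=0$ on $(0,\infty)\times(-\infty,0]$ with $|w|\le Cy^{1+\gamma}$. Then $w=0$.
\end{theo}

\subsection{A resolvent estimate}
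In Theorem \ref{t:inner}, the linearized flux $j=\Phi\p_y^3u+\Phi'''u$ solves
\[
\p_tj+\cL j=0,\qquad\cL j=\Phi j''''+\mu\Phi^{-1}j'.
\]
Let $\cH=L^2(\R,dy/\Phi)$ and $\mathcal V=\{j\in\cH:j''\in L^2(\R)\}$. Both spaces contain the constants. Interpolation on unit intervals gives $\|j'\|_\cH\le C(\|j''\|_{L^2}+\|j\|_\cH)$. It follows that $C_c^\infty$ is dense in $\mathcal V$, and that the form
\[
\int_\R\big(j''\bar k''+\mu\Phi^{-2}j'\bar k\big)dy,\qquad j,k\in\mathcal V,
\]
is closed and sectorial. The associated operator is $\cL$, with domain $\{j\in\mathcal V:\Phi j''''\in\cH\}$. Thus $-\cL$ generates an analytic semigroup on $\cH$.

\begin{prop}\label{p:res}
If $\mu_1$ is small, $0<\mu\le\mu_1$, $\lambda\neq0$ and $|\arg\lambda|\le\frac{2\pi}3$, then $\lambda+\cL$ is invertible and
\[
\|(\lambda+\cL)^{-1}\|\le C(|\lambda|^{-1}+|\lambda|^{-3}).
\]
\end{prop}

\begin{proof}
All constants in this proof are independent of $\mu$ and $\lambda$. In the sector we have
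\bq\label{sector}
|X+\lambda Y|\ge\tfrac12(X+|\lambda|Y)\qquad\text{for }X,Y\ge0 .
\eq
By the Lax--Milgram lemma the claim holds when $|\lambda|\ge C_0\mu$, for a suitable $C_0$. The sector is connected, so for the remaining $\lambda$ it suffices to prove the bound as an a priori estimate. For these $\lambda$ the length $L=|\lambda|^{-1/2}\ge(C_0\mu_1)^{-1/2}$ is as large as we wish.

Let $(\lambda+\cL)j=f$, and put
\[
g=j-j(0),\quad b_0=\lambda j(0),\quad b_1=j'(0),\quad b_2=j''(0),
\]
\[
\nu=\mu+L^{-1},\qquad m=|b_0|+\nu|b_1|+L^3\|f\|_\cH .
\]
Then
\bq\label{res}
g''''+\frac{\lambda g}\Phi+\frac{\mu g'}{\Phi^2}=\frac{f-b_0}\Phi .
\eq

{\bf Step 1.} (Energy estimate.) Let $\chi\in C_c^\infty(\R)$ equal $1$ near $0$, and let $g_1=g-b_1y\chi(y/L)$. Since $g_1(0)=g_1'(0)=0$, Hardy's inequality gives $\|g_1/y^2\|_{L^2}+\|g_1'/y\|_{L^2}\le C\|g_1''\|_{L^2}$. Write $[k]=\|k''\|_{L^2}+L^{-1}\|k\|_\cH$. We have $[y\chi(y/L)]\le CL^{-1/2}$ and
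\[
\int\frac{|g'g_1|}{\Phi^2}\le C([g_1]+|b_1|)[g_1],\qquad\int\frac{|g_1|}\Phi\le CL^{1/2}[g_1].
\]
For the last bound we use Hardy's inequality on $|y|\le L$ and the norm of $\cH$ on $|y|\ge L$. Testing \eqref{res} with $\bar g_1$ and using \eqref{sector}, we find
\[
[g_1]\le C\big(L^{1/2}|b_0|+(\mu+L^{-1/2})|b_1|+L\|f\|_\cH\big).
\]
Hence $[g]\le CmL^{1/2}$. Since $|b_1|\le mL$, this implies
\bq\label{g}
|g'|\le CmL\Big(1+\frac{|y|}L\Big)^{1/2},\qquad|g|\le CmL|y|\Big(1+\frac{|y|}L\Big)^{1/2},\qquad\int\frac{|g|}\Phi\le CmL\log L .
\eq

{\bf Step 2.} (Expansion near the neck.) Let $e=g'-b_1-\frac12b_2\Phi'$. We claim that
\bq\label{e}
|b_2|\le Cm\log L,\qquad|e(y)|\le Cm|y|\log(2+|y|)\quad\text{on }\R .
\eq
We have $e(0)=e'(0)=0$. Since $\Phi''''=-\mu\Phi'/\Phi^2$,
\[
e'''+\frac{\mu e}{\Phi^2}=\frac{f-b_0-\lambda g}\Phi-\frac{\mu b_1}{\Phi^2}.
\]
For $0\le y\le L$, the right-hand side has norm at most $Cm/\jy$ in $L^1(y,L)$, by \eqref{g}. By Step 1 there are points $y_1\in[\frac L2,\frac{5L}8]$ and $y_2\in[\frac{7L}8,L]$ at which $|g''|\le Cm$. Also $\int_{L/2}^L|g''''|\le Cm/L$ by \eqref{res}. Hence $|g'''(L)|\le Cm/L$, and $|e''(L)|\le Cm/L+C\mu|b_2|/L^2$.

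Let $S=\sup_{[0,L]}\jy|e''|$, so that $|e'|\le CS\log(2+y)$ and $|e|\le CSy\log(2+y)$ on $[0,L]$. We integrate the equation for $e$ from $y$ to $L$, and we evaluate $g''=e'+\frac12b_2\Phi''$ at $y_1$. This gives
\[
S\le Cm+C\mu|b_2|/L+C\mu S,\qquad|b_2|\le Cm+CS\log L .
\]
Thus $S\le Cm$, and \eqref{e} holds on $[0,L]$. The interval $[-L,0]$ is treated in the same way. For $|y|\ge L$ we use \eqref{g} and the bound on $b_2$.

{\bf Step 3.} (Testing with a constant.) We test \eqref{res} with $1$. We have $\int\Phi^{-1}=\pi+O(\mu)$, $\int\Phi^{-2}=\frac\pi2+O(\mu)$ and $\int\Phi'\Phi^{-2}=0$. So \eqref{g} and \eqref{e} give
\bq\label{b0}
b_0=-\frac\mu2b_1+O\Big(m\Big(\mu+\frac{\log L}L\Big)\Big),\qquad\text{and hence}\qquad m\le C\nu|b_1|+CL^3\|f\|_\cH .
\eq

{\bf Step 4.} (Testing on each half-line.) Let $G$ be the function of Lemma \ref{l:G}, and set $k_\omega(y)=\omega^{-1}G(\omega y)$ and $\omega_\pm=(\lambda/A_\pm)^{1/2}$. For $y>0$ the function $k=k_{\omega_+}$ satisfies
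\[
k''''=-\frac{\lambda k}{A_+y^2},\qquad k(0)=0,\quad k'(0)=1,\quad k''(0)=-\frac\pi2\omega_+,
\]
as well as $|k|\le Cye^{-c\sqrt{y/L}}$ and $|k-y|\le Cy\min(1,y/L)$. We multiply \eqref{res} by $k$ and integrate by parts on $(0,\infty)$:
\[
b_2+\frac\pi2\omega_+b_1+b_0\int_0^\infty\frac k\Phi+\mu\int_0^\infty\frac{g'k}{\Phi^2}
=\int_0^\infty\frac{fk}\Phi+\lambda\int_0^\infty gk\Big(\frac1{A_+y^2}-\frac1\Phi\Big).
\]
By \eqref{Phi2} and \eqref{g}, the right-hand side is bounded by
\[
CL^{1/2}\|f\|_\cH+\frac{Cm}L\int_0^\infty\frac{1+\mu y\log(2+y)}\Phi e^{-c\sqrt{y/L}}dy\le\frac{Cm}L(1+\mu\log^2L)\le C\nu m .
\]
Next, $\int_0^\infty k\Phi^{-2}=\frac12+O(\nu)$ and $\int_0^\infty k\Phi'\Phi^{-2}=\int_0^\infty\Phi^{-1}+O(L^{-1}\log L)$. By \eqref{e} and the definition of $A_+$,
\[
\mu\int_0^\infty\frac{g'k}{\Phi^2}=\frac\mu2b_1+(A_+-1)b_2+O(\mu m).
\]
Finally, $|A_+\Phi^{-1}-\jy^{-2}|\le C\mu\jy^{-3}\log(2+y)$ and $|k-k_{\sqrt\lambda}|\le C\mu L^{-1}y^2e^{-c\sqrt{y/L}}$. Therefore
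\[
A_+\int_0^\infty\frac k\Phi=\Gamma+O(\mu),\qquad\Gamma:=\int_0^\infty\frac{k_{\sqrt\lambda}}{1+y^2}dy=\log L+O(1).
\]
The reflection $y\mapsto-y$ changes $(\mu,b_1,A_+)$ into $(-\mu,-b_1,A_-)$ and leaves $b_0,b_2,\Gamma$ unchanged. We have thus obtained the two relations
\[
A_\pm b_2\pm\frac\pi2\omega_\pm b_1+\frac\mu2b_1+\frac{\Gamma b_0}{A_\pm}=O(\nu m).
\]

{\bf Step 5.} (Conclusion.) We divide these relations by $A_\pm$ and subtract, which eliminates $b_2$. Since $A_+^{-2}-A_-^{-2}=-\pi\mu+O(\mu^2)$, inserting \eqref{b0} gives
\[
\Big(\sqrt\lambda+\frac{\mu^2}2\log L\Big)b_1=O\big(m(\nu+\mu^2\log L)\big).
\]
The bracket on the left has real part at least $\frac12(L^{-1}+\mu^2\log L)$. Hence
\[
\nu|b_1|\le Cm\Big(\frac{\nu^2}{L^{-1}+\mu^2\log L}+\nu\Big)\le Cm\Big(\frac1{\log L}+\nu\Big).
\]
For small $\mu_1$, \eqref{b0} now yields $m\le CL^3\|f\|_\cH$. We conclude that $\|j\|_\cH\le CL^2|b_0|+\|g\|_\cH\le CL^5\|f\|_\cH$.
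\end{proof}

\subsection{Proof of Theorem \ref{t:inner}}
By \eqref{Phi1}, interior estimates on rectangles of width $\jy/2$ and duration $\jy^2$ give $|\p_y^i\p_t^ku|\le C_{ik}\jy^{\gamma-i-2k}$. Thus $j=\Phi\p_y^3u+\Phi'''u$ is a bounded smooth curve in $\cH$ with values in the domain of $\cL$, and $j(t)=e^{-\tau\cL}j(t-\tau)$ for all $\tau>0$. By Proposition \ref{p:res}, in the formula
\[
\cL^4e^{-\tau\cL}=\frac1{2\pi i}\int\lambda^4e^{\lambda\tau}(\lambda+\cL)^{-1}d\lambda
\]
we may move the contour to the rays $\arg\lambda=\pm\frac{2\pi}3$. This gives $\|\cL^4e^{-\tau\cL}\|\le C\tau^{-2}$ for $\tau\ge1$. Letting $\tau\to\infty$ we find $\p_t^4j=0$, and so $\p_t^5u=0$. Since $u$ is bounded in time, it is stationary.

The functions $\Phi$, $\p_\mu\Phi$, $Z$, $\Phi'$ solve the stationary equation, as we see by differentiating $H_\theta$ in its parameters. No nontrivial combination of them is $o(|y|)$ at both ends. Indeed, the terms of order $y^2$ force the first two coefficients to vanish, because $(A_+/A_-)'\ne0$. The term $y\log|y|$ then removes $Z$, because $\mu\ne0$, and $\Phi'$ grows linearly. So these four functions form a basis of the stationary solutions, and $u=0$.\qed

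\subsection{Proof of Theorem \ref{t:outer}}
After a one-sided mollification in time we may assume that $|\p_t^kw|\le C_ky^{1+\gamma}$ for all $k$. For $y\ge1$, interior estimates give $|\p_y^i\p_t^kw|\le C_{ik}y^{1+\gamma-i-2k}$. For $y\le1$ the equation gives $\p_y^4\p_t^kw=O(y^{\gamma-1})$. Thus $\p_t^kw$ is bounded in $C^3([0,1])$, and it vanishes at $y=0$ with its first derivative. For $j=\p_tw$ we may therefore integrate by parts:
\[
\frac d{dt}\int_0^\infty\frac{j^2}{y^2}=-2A\int_0^\infty|\p_y^2j|^2,\qquad\frac d{dt}\int_0^\infty|\p_y^2j|^2=-\frac2A\int_0^\infty\frac{|\p_tj|^2}{y^2}.
\]
Since $\int j^2/y^2$ is bounded, $\int|\p_y^2j|^2$ is integrable on $(-\infty,0)$. It is also nonincreasing, so it vanishes. Hence $j=0$ and $w$ is a cubic polynomial in $y$. The bound $|w|\le Cy^{1+\gamma}$ forces $w=0$.\qed

\section{Persistence of the neck}\label{s:apriori}

Fix $x_0\in I$ and $\Lambda\ge1$. We consider solutions of \eqref{eq}--\eqref{bc} which are smooth on $\bar I\times[0,T^*)$ and whose data satisfy on $\bar I$
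\bq\label{d1}
\Lambda^{-1}|x-x_0|^2<h_0<\Lambda,\qquad|\p_x^{i+1}(h_0h_0''')|<\Lambda h_0^{(\gamma-i)/2}\quad(0\le i\le4).
\eq
We also assume that $h_0$ has a nondegenerate local minimum whose parameters $\theta(0)$ satisfy
\bq\label{d2}
|a(0)-1|+|\mu(0)-\mu_*|+|\xi(0)-x_0|+\ell(0)<\kappa .
\eq

\begin{theo}[\bf A priori estimate]\label{t:apriori}
There exist $M,R,t_0,\kappa_0>0$, depending only on $P$, $x_0$ and $\Lambda$, such that the following holds if $\kappa\le\kappa_0$. For $0\le t<\min(t_0,T^*)$ we have
\bq\label{ht}
|\p_th|\le Mh^{\gamma/2}\quad\text{on }\bar I,
\eq
and $h(t)$ is an $M$-neck on $U=[x_0-R,x_0+R]$, with continuous parameters $\theta(t)$ and $|\xi(t)-x_0|\le R/4$. Outside $U$, $h(t)$ is bounded below by a positive constant and bounded in $C^4$, uniformly in $t$.
\end{theo}

\begin{proof}
Let $M>\Lambda+1$ be large, and set $R=M^{-4}$ and $\kappa_0=R^2$. The time $t_0=t_0(M)\le R^2$ is chosen in Step 2. In Steps 1 and 2 we assume that \eqref{ht} holds on $[0,t_1]$, for some $t_1<\min(t_0,T^*)$.

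{\bf Step 1.} (The parameters.) We follow the local minimum by the implicit function theorem. As long as $(a,\mu)\in\cK$, $|\xi-x_0|\le\eta R$ and $\ell\le\eta R$, we have $\rho\le2R$ on $U$, so $h(t)$ is an $M$-neck there. By \eqref{neck} and \eqref{ht},
\[
\|H_{\theta(t)}-H_{\theta(0)}\|_{C(U)}\le CMR^{2+\gamma}+CMR^\gamma t\le CR^2/M .
\]
We apply \eqref{par1} at scale $R$ and use \eqref{d2}. This gives
\bq\label{close}
|a-1|+|\mu-\mu_*|+\frac{|\xi-x_0|+\ell}R\le\frac CM .
\eq
For large $M$ this improves the assumed bounds. They therefore hold on $[0,t_1]$.

{\bf Step 2.} (Away from the neck.) By \eqref{ht}, $|h^{1-\gamma/2}-h_0^{1-\gamma/2}|\le Mt$. If $t_0$ is small, it follows that $h\le2\Lambda$ on $\bar I$, and that $h\ge c(M)>0$ on $O=\{x\in\bar I:|x-x_0|\ge R^2/2\}$. By \eqref{bc} we have $\int_I\p_x^3h=0$, so $J$ has a zero at each time. Since $\p_xJ=-\p_th$, we get $|J|+|\p_xJ|\le C(M)$. Hence $h$ is bounded in $C^4(O)$. Now (P) and \eqref{d1} give $|\p_th(x,t)-\p_th(x,0)|\le C(M)t^{1/2}$ for $|x-x_0|\ge R^2$. After decreasing $t_0(M)$, we obtain
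\bq\label{away}
|\p_th|\le(\Lambda+1)h^{\gamma/2}\qquad\text{for }|x-x_0|\ge R^2,\ t\le t_1 .
\eq

{\bf Step 3.} (Rescaling.) It remains to prove \eqref{ht} for some large $M$. If this is impossible, there are $M_k\to\infty$, solutions $h^k$, first times $t_k>0$ and points $x_k$ at which equality holds in \eqref{ht}. Steps 1 and 2 apply on $[0,t_k]$. By \eqref{away}, $|x_k-x_0|\le R_k^2$. By \eqref{neck} and \eqref{close}, $r_k=h^k(x_k,t_k)^{1/2}\le CR_k/M_k$. Define
\[
h_k(x,t)=r_k^{-2}h^k(x_k+r_kx,t_k+r_k^2t),\qquad\eps_k=M_kr_k^\gamma,\qquad u_k=\eps_k^{-1}\p_th_k
\]
for $|x|\le R_k/(2r_k)$ and $-S_k\le t\le0$, where $S_k=t_k/r_k^2$. The spatial intervals exhaust $\R$, and $\eps_k\to0$. Each $h_k(t)$ is an $\eps_k$-neck, with parameters $\theta_k(t)$ and corresponding flux $q_k(t)$. Moreover
\[
h_k(0,0)=1,\qquad|u_k(0,0)|=1,\qquad|u_k|\le h_k^{\gamma/2}.
\]
We extend $h_k,u_k,\theta_k$ to $t<-S_k$ by their values at $-S_k$. By \eqref{d1},
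\bq\label{early}
|\p_x^iu_k|\le\frac\Lambda{M_k}h_k^{(\gamma-i)/2}\qquad\text{for }t\le-S_k,\ 0\le i\le4 .
\eq

Since $h_k(0,0)=1$, the parameters $\theta_k(0)$ are bounded. Along a subsequence they converge to some $\theta=(a,\mu,\xi,\ell)$ with $\ell\ge0$. Let $H=H_\theta$. By \eqref{neck} and $|\p_th_k^{1-\gamma/2}|\le\eps_k$, we have $h_k\to H$ locally uniformly on $\R\times(-\infty,0]$. In particular $H(0)=1$.

On compact subsets of $Q=\{H>0\}\times(-\infty,0]$, the difference $h_k-H_{\theta_k(t)}$ tends to $0$ in $C^4_x$, and $H_{\theta_k(t)}$ is bounded in $C^5_x$. So $\p_x^ih_k\to H^{(i)}$ uniformly there for $i\le4$. By \eqref{early}, $u_k$ solves \eqref{lin} with coefficient $h_k$ and a right-hand side which tends to $0$ locally uniformly in $Q$. By (P), a subsequence converges locally uniformly in $Q$, with three space derivatives, to a solution of
\[
\p_tu+\p_x(H\p_x^3u+H'''u)=0,\qquad|u|\le H^{\gamma/2},\qquad|u(0,0)|=1 .
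\]
This solution is smooth in $Q$. If $\ell>0$, it contradicts Theorem \ref{t:inner} after a change of scale.

{\bf Step 4.} (The case $\ell=0$.) Now $h_k(\xi,t)\to0$. By \eqref{neck}, $\ell_k(t)+|\xi_k(t)-\xi|\to0$ locally uniformly in $t$. For fixed $s,t\le0$ we have $\|H_{\theta_k(t)}-H_{\theta_k(s)}\|_{C(\xi+\Omega)}=O(\eps_k)$. The logarithm in \eqref{par2} then gives
\bq\label{noflux}
q_k(t)-q_k(s)=o(\eps_k).
\eq
Consider
\[
w_k=\eps_k^{-1}\big(h_k\p_x^3h_k-q_k\big)=-\int_{\xi_k(t)}^xu_k\,dx'.
\]
By dominated convergence $w_k\to w=-\int_\xi^xu\,dx'$, and $|w|\le C|x-\xi|^{1+\gamma}$. For $x\ne\xi$, \eqref{early} and \eqref{noflux} give
\[
w_k(x,t)-w_k(x,s)=\int_s^t\big(h_k\p_x^3u_k+u_k\p_x^3h_k\big)dt'+o(1).
\]
In the limit $\p_tw=H\p_x^3u=-aA_\pm(x-\xi)^2\p_x^4w$. Theorem \ref{t:outer}, applied on each side of $\xi$, gives $w=0$. Thus $u=0$, which is again a contradiction.
\end{proof}

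From now on $M,R,t_0$ are fixed. Constants may depend on them, but not on $\kappa$.

\begin{lemm}\label{l:holder}
Let $r>0$ be small, and let $s,t\in[0,\min(t_0,T^*))$ satisfy $|s-t|\le r^2$ and $\ell(t)\le r^{1+\gamma}$. Then
\[
r\,|(a,\mu)(s)-(a,\mu)(t)|+|\xi(s)-\xi(t)|+\ell(s)\le Cr^{1+\gamma}.
\]
\end{lemm}

\begin{proof}
Let $s'$ lie between $s$ and $t$. By \eqref{ht}, $h(\xi(t),s')^{1-\gamma/2}\le Cr^2$. By \eqref{neck}, $\ell(s')+|\xi(s')-\xi(t)|\le Cr^{2/(2-\gamma)}\le\eta r$. Then \eqref{neck} and \eqref{ht} give $|H_{\theta(s)}-H_{\theta(t)}|\le Cr^{2+\gamma}$ for $|x-\xi(t)|\le r$. We conclude by \eqref{par1} at scale $r$.
\end{proof}

\section{An equation for the flux}\label{s:flux}

Let $h$ be as in Theorem \ref{t:apriori}. We now require that the fluid to the right of the neck initially moves away from it. More precisely, for a fixed $d>0$,
\bq\label{d3}
\int_{|x-x_0|<d}\big|h_0'''-H_{\theta(0)}'''-6\cdot\mathbf 1_{\{x>\xi(0)\}}\big|\,dx<\Lambda\,\ell(0).
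\eq
Let $\kappa$ and $T>0$ be small, and let $\mathcal T\subset[0,\min(T,T^*))$ be an interval containing $0$. We assume in this section that, for some $x_*$ and some $(\bar a,\bar\mu)\in\cK$,
\bq\label{H}
\ell(s)+|\xi(s)-x_*|\le C(T-s)^\beta,\qquad|(a,\mu)(s)-(\bar a,\bar\mu)|\le C(T-s)^{\gamma/2}\qquad(s\in\mathcal T).
\eq
We translate $x$ so that $x_*=0$, and set
\[
\alpha_\pm=\bar aA_\pm(\bar\mu),\qquad V=\frac{24}{\alpha_-^{-2}-\alpha_+^{-2}}.
\]
Note that $V$ is bounded above and below by positive constants, and that $q\asymp\ell$.

Let $\Xi$ be the kernel of Lemma \ref{l:Xi}. Let $\chi$ be a fixed cutoff, equal to $1$ near $0$ and supported in $|x|<\frac12\min(R,d)$. With $\varphi_\pm(x,\tau)=\chi(x)\Xi(|x|,\alpha_\pm\tau)$ we define
\[
B_\pm(s,\tau)=\p_xh(0,s)-\int_{\pm x>0}\p_x^3h(x,s)\varphi_\pm(x,\tau)dx,\qquad\Delta=\frac V{12}\Big(\frac{B_+}{\alpha_+}-\frac{B_-}{\alpha_-}\Big).
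\]
One may think of $-B_\pm/(2\alpha_\pm)$ as the vertices of the two parabolas seen at distance $\sqrt\tau$, and of $\Delta$ as a multiple of their overlap.

\begin{lemm}\label{l:Delta}
Let $s\in\mathcal T$ and $\delta=T-s$. Then
\begin{align}
\Delta(s,\delta^{5/4})&=q(s)\Big(\log\frac{\delta^{5/4}}{q(s)^2}+O(1)\Big)+O(\delta^{9/8}),\label{D1}\\
(\p_s-\p_\tau)\Delta(s,\tau)&=-\frac{q(s)}\tau+N(s,\tau)\qquad(0<\tau\le\delta),\label{D2}\\
\p_\tau\Delta(0,\tau)&=\frac{q(0)}\tau-V+N_0(\tau)\qquad(0<\tau\le T),\label{D3}
\end{align}
where, for $i=0,1,2$,
\bq\label{N}
|\p_\tau^iN(s,\tau)|\le C\delta^{7/4}\tau^{-3/2-i},\qquad|\p_\tau^iN_0(\tau)|\le CT^{7/4}\tau^{-3/2-i}.
\eq
\end{lemm}

\begin{proof}
We write the computations for $B_+$, with $\varphi=\varphi_+$, $\alpha=\alpha_+$ and $H=H_{\theta(s)}$. Those for $B_-$ follow by reflection, which changes the signs of $B$, $\xi$ and $q$. The cutoff produces errors which are $O(\tau^{10})$ together with their $\tau$-derivatives, and we omit them.

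{\bf Step 1.} (Proof of \eqref{D1}.) Let $\tau=\delta^{5/4}$ and $L=\sqrt\tau$. By \eqref{H}, $\ell+|\xi|\ll L$. By \eqref{neck}, replacing $h$ by $H$ in $B_+$ costs $O(L^{1+\gamma})=O(\delta^{19/16})$. We have $|\varphi-x|\le Cx^2/L$ on $[0,L]$, $|\varphi|\le CL$, and $0<H'''\le C\ell\rho^{-2}$. Hence
\[
H'(0)-\int_0^\infty H'''\varphi=H'(0)-\int_0^LxH'''+O\Big(\ell+\frac{\xi^2}L\Big)=H'(L)-LH''(L)+O\Big(\ell+\frac{\xi^2}L\Big).
\]
By \eqref{Phi2} and \eqref{Z},
\[
H'(L)-LH''(L)=a\ell Z'\Big(\frac{L-\xi}\ell\Big)-\xi H''(L)=-\frac q{aA_+}\log\frac L\ell-2aA_+\xi+O(\ell).
\]
By \eqref{H}, $\xi^2/L=O(\delta^{9/8})$, and replacing $aA_+(\mu)$ by $\alpha$ also costs $O(\delta^{9/8})$. We arrive at
\[
B_\pm=-2\alpha_\pm\xi-\frac q{2\alpha_\pm}\log\frac\tau{q^2}+O(q+\delta^{9/8}).
\]
The position $\xi$ cancels in $\Delta$, and \eqref{D1} follows.

{\bf Step 2.} (Proof of \eqref{D2}.) We use $\p_sh=-\p_x(J-J(0,s))$ and integrate by parts four times. At $x=0$ we have $\varphi=0$ and $\p_x\varphi=1$, so the term $\p_s\p_xh(0,s)$ cancels, and
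\[
\p_sB_+=\p_sh(0,s)\,\p_x^2\varphi(0^+,\tau)-\int_0^\infty\frac{J-J(0,s)}{\alpha x^2}\p_\tau\varphi\,dx .
\]
By \eqref{Xi2} it follows that
\bq\label{dB}
(\p_s-\p_\tau)B_+=\frac{J(0,s)}{2\alpha\tau}+\p_sh(0,s)\,\p_x^2\varphi(0^+,\tau)+\int_0^\infty\p_x^3h\,(\alpha x^2-h)\frac{\p_\tau\varphi}{\alpha x^2}dx .
\eq
Here $\p_x^2\varphi(0^+,\tau)$ is a constant multiple of $\tau^{-1/2}$. By \eqref{ht} and \eqref{H}, $|\p_sh(0,s)|\le C\delta^{\beta\gamma}$ and $|J(0,s)-q|\le C\delta^{\beta(1+\gamma)}$. Since $\tau\le\delta$ and $\beta\gamma>\frac34$, the corresponding errors satisfy \eqref{N}.

For the integral, \eqref{Phi2}, \eqref{neck} and \eqref{H} give, for $x>0$ in the support of $\chi$,
\begin{align*}
|h-\alpha x^2|&\le C\big(\rho^{2+\gamma}+\rho\,\sigma(\ell)+|\xi|(|\xi|+\rho)+\delta^{\gamma/2}x^2\big)\le C\delta^{9/10}(\delta^{9/10}+\rho)\big(1+x/\sqrt\delta\big)^2,\\
|\p_x^3h|&\le C(\ell\rho^{-2}+\rho^{\gamma-1}).
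\end{align*}
Against a weight which decays rapidly at scale $\sqrt\delta$, the function $|\p_x^3h|$ has bounded integral, and $\rho|\p_x^3h|$ has integral at most $C(\sigma(\ell)+\delta^\beta)\le C\delta^{9/10}$. Therefore
\bq\label{quad}
\int_{\{x>0\}\cap\operatorname{supp}\chi}|\p_x^3h|\,|h-\alpha x^2|\,e^{-c(x/\sqrt\delta)^{1/2}}dx\le C\delta^{9/5}.
\eq
By \eqref{Xi1}, the integral in \eqref{dB} satisfies \eqref{N}. Thus $(\p_s-\p_\tau)B_\pm=q/(2\alpha_\pm\tau)$ up to such errors, which proves \eqref{D2}.

{\bf Step 3.} (Proof of \eqref{D3}.) Let $s=0$. By \eqref{d3} and \eqref{H}, on the support of $\chi$,
\[
h_0'''=\frac{q(0)}{\alpha_\pm x^2}+6\cdot\mathbf 1_{\{x>0\}}+H'''\,\frac{\alpha_\pm x^2-H}{\alpha_\pm x^2}+e,\qquad\|e\|_{L^1}\le CT^\beta .
\]
We integrate against $-\p_\tau\varphi_\pm$. By \eqref{Xi2}, the first term gives $-q(0)/(2\alpha_\pm\tau)$. The second gives $-12\alpha_+$ for $B_+$ and nothing for $B_-$. The third satisfies \eqref{N}, since \eqref{quad} also holds for $H$. So does the last, since $|\p_\tau^{i+1}\varphi_\pm|\le C\tau^{-1/2-i}$.
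\end{proof}

For $t\in\mathcal T$ we set $\delta=T-t$ and $t'=t+\delta^{5/4}$. Integrating \eqref{D2} along the line $\tau=t'-s$ and using \eqref{D1}, we obtain
\bq\label{flux}
q(t)\Big(\log\frac{\delta^{5/4}}{q(t)^2}+O(1)\Big)+\int_0^t\frac{q(s)}{t'-s}ds=\Delta(0,t')+\int_0^tN(s,t'-s)ds+O(\delta^{9/8}).
\eq
Since $q\le C\delta^\beta$, the factor multiplying $q(t)$ is at least $\frac12\log(1/\delta)$ when $T$ is small.

\section{Proof of Theorem \ref{main}}

In Steps 1--4, $h$ is a solution which is smooth up to $t=0$ and whose datum satisfies \eqref{d1}, \eqref{d2} and \eqref{d3}, with $\kappa$ small.

{\bf Step 1.} (Pinch off.) Let $T=\ell(0)^{1/2}$, and suppose that $T^*>T/2$. By Lemma \ref{l:holder} with $r^2=T$, \eqref{H} holds on $\mathcal T=[0,T/2]$, with $x_*=\xi(0)$ and $(\bar a,\bar\mu)=(a,\mu)(0)$. We use \eqref{flux} at $t=T/2$. Its left-hand side is positive. By \eqref{N}, the integral of $N$ is $O(T^{9/8})$. Since $q(0)\asymp T^2$, \eqref{D1} gives $\Delta(0,T^{5/4})=O(T^{9/8})$. Integrating \eqref{D3} from $T^{5/4}$ to $t'$ then gives $\Delta(0,t')=-VT/2+O(T^{9/8})$. So the right-hand side of \eqref{flux} is negative for small $T$, a contradiction. We have proved that
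\[
T^*\le\tfrac12\ell(0)^{1/2}<t_0 .
\]

From now on $T=T^*$. By \eqref{ht}, $h(t)$ converges uniformly as $t\to T$, and the limit has a zero by the continuation criterion. Since $h$ is bounded below outside $U$ and $\min_Uh=a\ell^2$, we get $\ell(t)\to0$. We apply Lemma \ref{l:holder} with $r^2=T-s$ and let $t\to T$. It shows that $\theta(t)$ converges to a limit $(\bar a,\bar\mu,x_*,0)$, and that \eqref{H} holds on $\mathcal T=[0,T)$. We use Section \ref{s:flux} with these values.

{\bf Step 2.} (Expansion at the final time.) We claim that
\bq\label{taylor}
\int_0^tN(s,t'-s)ds=\int_0^TN(s,T-s)ds-(T-t')\int_0^T\p_\tau N(s,T-s)ds+O(\delta^{9/8}).
\eq
By \eqref{N}, the range $T-s\le2\delta$ contributes $O(\delta^{9/8})$ to each of the three terms. On the range $T-s\ge2\delta$, Taylor's formula leaves a remainder of at most $C\delta^2\int_{2\delta}^\infty\tau^{-7/4}d\tau=C\delta^{5/4}$. This proves \eqref{taylor}. Its last integral is $O(T^{1/4})$. Likewise, treating $\delta\le T/2$ and $\delta>T/2$ separately, we find
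\[
\int_{t'}^TN_0\,d\tau=(T-t')N_0(T)+O(\delta^{9/8}),\qquad N_0(T)=O(T^{1/4}).
\]
Letting $t\to T$ in \eqref{flux}, and using $q(s)\le C(T-s)^\beta$, we get
\[
\int_0^T\frac{q(s)}{T-s}ds=\Delta(0,T)+\int_0^TN(s,T-s)ds .
\]
We subtract this from \eqref{flux} and use \eqref{D3}. The term $q(0)\log(T/t')$ is accounted for by setting $q(s)=q(0)$ for $s<0$. With a constant $V'=V+O(T^{1/4})$, the result is
\bq\label{flux2}
q(t)\Big(\log\frac{\delta^{5/4}}{q(t)^2}+O(1)\Big)+\int_{-\infty}^t\frac{(T-t')\,q(s)}{(t'-s)(T-s)}ds=V'\delta+Y(\delta)+O(\delta^{9/8}),
\eq
where $Y(\delta)=\int_{T-\delta}^Tq(s)(T-s)^{-1}ds=O(\delta^\beta)$.

The integral on the left is positive, so $\delta Y'=q\le2(Y+C\delta)/\log(1/\delta)$. This implies $(\delta^{-1/2}Y)'\le C\delta^{-1/2}$, and hence $Y\le C\delta$. Consequently
\bq\label{upper}
q(t)\le\frac{C\delta}{\log(1/\delta)}\qquad(0\le t<T).
\eq

{\bf Step 3.} (The rate.) We write
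\[
T-t=e^{-z},\qquad q(t)=e^{-z}f(z),\qquad F(z)=V'-\int_{-\infty}^zf,\qquad z_0=\log\frac1T .
\]
The number $z_0$ is as large as we wish. By \eqref{upper}, $0<f\le C/z$ for $z\ge z_0$, while $f(z)=f(z_0)e^{z-z_0}$ for $z\le z_0$. So $F$ is decreasing, and $F=V+O(1/z_0)$ on $(-\infty,z_0]$. We substitute $T-s=e^{-z+y}$ in \eqref{flux2} and set $K_z(y)=(e^y-1+e^{-z/4})^{-1}$. The integral on the left becomes
\[
\delta\int_0^\infty\big[(1-e^{-z/4})+(1-e^{-z/4})^2K_z(y)\big]f(z-y)dy .
\]
Thus, for $z\ge z_0$,
\bq\label{flux3}
f(z)\Big(\frac34z+2\log\frac1{f(z)}+O(1)\Big)+\int_0^\infty K_z(y)f(z-y)dy=F(z)+\int_0^\infty e^{-y}f(z+y)dy+O(e^{-z/8}).
\eq

Suppose that $F(z)\ge z^{-2}$ on $[z_0,z_1]$, and let $z$ lie in this interval. We use \eqref{flux3} at all points to the right of $z$, drop the integral on the left, and recall that $F$ decreases. This gives
\[
\sup_{[z,\infty)}f\le CF(z)/z .
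\]
Hence $g=zf/F$ is bounded on $[z_0-1,z_1]$, and $|(\log(F/z))'|\le C/z$ there. It follows that
\begin{align*}
f(z-y)&\le Ce^{y/2}F(z)/z&&(y\ge0),\\
f(z-y)&=\big(g(z-y)+O(1/z)\big)F(z)/z&&(0\le y\le1).
\end{align*}
Also $f\log(1/f)\le CFz^{-1}\log z$, because $\sigma$ is increasing near $0$ and $F/z\ge z^{-3}$. Finally $\int_0^1K_z=z/4+O(1)$, and $K_z(y)\le Ce^{-y}$ for $y\ge1$. Dividing \eqref{flux3} by $F(z)$, we obtain
\[
\frac34g(z)+\frac1z\int_0^1K_z(y)g(z-y)dy=1+O\Big(\frac{\log z}z\Big),
\]
and therefore
\[
|g(z)-1|\le\frac13\sup_{[z-1,z]}|g-1|+C\frac{\log z}z .
\]
The weight $\varpi(z)=2^{z_0-z}+z^{-1}\log z$ satisfies $\varpi(z-y)\le2\varpi(z)$ for $0\le y\le1$. So $S=\sup_{[z_0-1,z_1]}|g-1|/\varpi$ obeys $S\le\frac23S+C$. We conclude that
\[
|g-1|\le C\varpi,\qquad\big|(\log(zF))'\big|=\frac{|1-g|}z\le\frac{C\varpi}z\qquad\text{on }[z_0,z_1],
\]
with $C$ independent of $z_1$.

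The integral of $\varpi/z$ over $[z_0,\infty)$ is $O(z_0^{-1}\log z_0)$. Hence $zF(z)\ge\frac12Vz_0$ on $[z_0,z_1]$, which improves the assumption $F\ge z^{-2}$. The estimates thus hold for all $z\ge z_0$. They show that $zF(z)$ tends to a limit $c_0>0$, and that $g\to1$. This means that $z^2f(z)\to c_0$, that is,
\bq\label{qrate}
q(t)=(c_0+o(1))\frac{T-t}{\log^2(T-t)} .
\eq

{\bf Step 4.} (The singularity.) For $t$ near $T$, the minimum of $h$ is attained only at $\xi(t)$, and $h_m=a\ell^2=q^2/(a^3\mu^2)$. By \eqref{neck} and Theorem \ref{t:apriori}, $\p_x^2h$ is bounded and
\[
\|\p_x^3h\|_{L^\infty}=\frac{a\mu}\ell+O(\ell^{\gamma-1})=\frac{\bar a^3\bar\mu^2+o(1)}{q}.
\]
So \eqref{qrate} gives \eqref{rate}. Statement (2) follows from \eqref{neck} and the convergence of $(a,\mu)$. Letting $t\to T$ in \eqref{neck}, we find on $U$ that $h(x,T)\asymp(x-x_*)^2$ and
\[
h(x,T)=\bar aA_\pm(\bar\mu)(x-x_*)^2+O(|x-x_*|^{2+\gamma}).
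\]
Moreover $T\le\kappa^{1/2}$ and $|x_*-x_0|\le\kappa+CT^\beta$. For small $\kappa$ we thus have (3), and $T<\eps/2$.

{\bf Step 5.} (The data.) We choose a function $h_*$ with $\|h_*-\phi\|_{H^1}<\eps/2$ and the following properties. It is smooth and positive on $\bar I\setminus\{x_0\}$. Near $\pm1$ it is a quadratic polynomial satisfying \eqref{bc}. For some $d>0$,
\[
h_*=A_\pm(\mu_*)(x-x_0)^2+(x-x_0)_+^3\qquad\text{for }0\le\pm(x-x_0)\le2d .
\]
To obtain $h_*$, approximate $\phi$ by a piecewise linear function which equals $1$ at $\pm1$ and vanishes only at $x_0$. Then modify this function in small neighborhoods of its nodes, keeping the slopes bounded.

Let $\chi_0$ and $\zeta$ be smooth with values in $[0,1]$. We require that $\chi_0=1$ for $|x-x_0|\le d$, that $\chi_0$ is supported in $|x-x_0|<2d$, and that $\zeta=0$ on $(-\infty,1]$ and $\zeta=1$ on $[2,\infty)$. For small $r>0$ set
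\[
\bar h_0=\chi_0\,\big(H_{(1,\mu_*,x_0,r)}+\psi\big)+(1-\chi_0)h_*,\qquad\psi=(x-x_0)^3\zeta\Big(\frac{x-x_0}r\Big).
\]
Then $\bar h_0\in\cA$, and its parameters at $x_0$ are $(1,\mu_*,x_0,r)$. As $r\to0$, $\bar h_0\to h_*$ in $H^1$, and smoothly away from $x_0$. For $|x-x_0|\le d$ we have $\bar h_0\asymp\rho^2$ and $|\psi^{(i)}|\le C_i\rho^{3-i}$. Since $H_\theta$ has constant flux, it follows that $|\p_x^{i+1}(\bar h_0\bar h_0''')|\le C_i\rho^{1-i}$ there. Also $\psi'''-6\cdot\mathbf 1_{\{x>x_0\}}$ is bounded and supported in $[x_0,x_0+2r]$. Hence \eqref{d1} and \eqref{d3} hold with $\Lambda$ independent of $r$. We fix $\kappa$ as required in Steps 1--4, and then $r<\kappa$ so small that $\|\bar h_0-\phi\|_{H^1}<\eps$.

{\bf Step 6.} (Stability.) The conditions \eqref{d1}, \eqref{d2} and \eqref{d3} are open in $C^8(\bar I)$. The solution $\bar h$ with datum $\bar h_0$ is smooth up to $t=0$. So $\bar h(t_1)$ satisfies these conditions for some $t_1\in(0,\eps/2)$.

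Let $h_0^n\in\cA$ converge to $\bar h_0$ in $H^1$, and let $v=h^n-\bar h$. Then $v=\p_x^2v=0$ at $\pm1$, and
\[
\frac12\frac d{dt}\|\p_xv\|_{L^2}^2+\int_Ih^n|\p_x^3v|^2=-\int_Iv\,\p_x^3\bar h\,\p_x^3v .
\]
As long as $t\le t_1$ and $h^n\ge\frac12\min_{\bar I\times[0,t_1]}\bar h$, this gives $\frac d{dt}\|\p_xv\|^2_{L^2}+c\|\p_x^3v\|_{L^2}^2\le C\|\p_xv\|_{L^2}^2$. By Gr\"onwall's lemma and the continuation criterion, for large $n$ the solution $h^n$ exists and obeys this lower bound on $[0,t_1]$. Moreover $v\to0$ in $L^\infty(0,t_1;H^1)\cap L^2(0,t_1;H^3)$. In particular $h^n(s_n)$ is bounded in $H^3$ for some $s_n\le t_1/2$. The bound of \cite{CENV18} and the Schauder estimates then show that $h^n(t_1)$ is bounded in every $C^k(\bar I)$. Hence $h^n(t_1)\to\bar h(t_1)$ in $C^8(\bar I)$.

It follows that there is $\eps'>0$ such that $h(t_1)$ satisfies \eqref{d1}, \eqref{d2} and \eqref{d3} whenever $h_0\in\cA$ and $\|h_0-\bar h_0\|_{H^1}<\eps'$. Steps 1--4, applied to $h(\cdot,t_1+\cdot)$, complete the proof.\qed

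\section{Proof of Theorem \ref{threshold}}

{\bf Part 1.} Let $v=h-h_P$. Since $\p_x^2h_P=P$ and $v(\pm1)=0$, we have
\[
\|v\|_{L^\infty}^2\le\tfrac14\|\p_xv\|_{L^1}^2\le\tfrac12\|\p_xv\|_{L^2}^2=E(h)-E(h_P)\le E(h_0)-E(h_P)<\big(1-\tfrac P2\big)^2 .
\]
As $h_P\ge1-\frac P2$, the solution is bounded below by a positive constant, and so it is global. As in \cite{CENV18}, the identity $\frac12\frac d{dt}\|\p_xv\|_{L^2}^2=-\int_Ih|\p_x^3v|^2$ and Poincar\'e's inequality give exponential decay.

{\bf Part 2.} By Theorem \ref{main}, the $H^1$ closure of $\cU$ contains every nonnegative $\phi\in H^1(I)$ which equals $1$ at $\pm1$ and has a zero. For $P<2$ we take $\phi=\frac P2x^2+(1-\frac P2)|x|$, which has $E(\phi)=E_*$. Together with Part 1, this gives $\inf_\cU E=E_*$. For $P\ge2$ we take $\phi=h_P$, which minimizes $E$.

Finally, let $P\ge2$ and $T^*=\infty$. By the pinch off theorem of \cite{CENV18}, $h_m(t_n)\to0$ for some $t_n\to\infty$. The functions $\phi_n=(h(t_n)-h_m(t_n))/(1-h_m(t_n))$ lie in the closure of $\cU$. Since the energy bounds $h(t_n)$ in $H^1$, we have $\|\phi_n-h(t_n)\|_{H^1}\to0$.\qed

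\appendix
\section{Two special functions}

\begin{lemm}\label{l:G}
There is an analytic function $G$ on $\{\operatorname{Re}z>0\}$, real on $(0,\infty)$, such that $z^2G''''=-G$. In the sector $|\arg z|\le\frac\pi3$, $G$ and its derivatives are $O(e^{-c\sqrt{|z|}})$ at infinity, and as $z\to0$,
\[
G\to0,\qquad G'\to1,\qquad G''\to-\frac\pi2,\qquad G'''=O(\log(1/|z|)).
\]
\end{lemm}

\begin{proof}
Let $\mathsf K_n$ denote the modified Bessel functions \cite[Chapter 10]{NIST}, and let $\Psi(z)=2z\,\mathsf K_2(2\sqrt z)$ for $|\arg z|<\pi$. The recurrence relations give
\[
\Psi'=-2\sqrt z\,\mathsf K_1(2\sqrt z),\qquad\Psi''=2\mathsf K_0(2\sqrt z),\qquad z^2\Psi''''=\Psi .
\]
As $z\to0$ we have $\Psi\to1$ and $\Psi'\to-1$, and $\Psi''+\log z$ has a finite limit. We set $G(z)=\frac i2(\Psi(iz)-\Psi(-iz))$. The equation and the three limits follow. The bound on $G'''$ comes from $G''''=O(1/|z|)$, and the decay from that of $\mathsf K_n$.
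\end{proof}

\begin{lemm}\label{l:Xi}
There is a real solution $\Xi(x,\tau)=\sqrt\tau\,\mathcal X(x/\sqrt\tau)$ of $\p_\tau\Xi+x^2\p_x^4\Xi=0$ on $x,\tau>0$ with the following properties. We have $\mathcal X\in C^2([0,\infty))$, $\mathcal X(0)=0$, $\mathcal X'(0)=1$, and $\mathcal X'''(z)=O(\log(1/z))$ near $0$. At infinity, $\mathcal X$ and its derivatives are $O(e^{-c\sqrt z})$. Moreover,
\begin{gather}
|\p_\tau^k\Xi|\le C_k\,x^2\tau^{-1/2-k}e^{-c(x/\sqrt\tau)^{1/2}}\qquad(k\ge1),\label{Xi1}\\
\int_0^\infty\frac{\p_\tau\Xi}{x^2}dx=\frac1{2\tau},\qquad\int_0^\infty\p_\tau\Xi\,dx=2 .\label{Xi2}
\end{gather}
\end{lemm}

\begin{proof}
Let $\mathcal C$ be the boundary of $\{|\lambda|\ge1,\ |\arg\lambda|\le\frac{2\pi}3\}$, oriented upwards, and define
\[
\Xi(x,\tau)=\frac1{2\pi i}\int_{\mathcal C}e^{\lambda\tau}\lambda^{-3/2}G(\sqrt\lambda\,x)\,d\lambda .
\]
The equation and the properties of $\mathcal X$ follow from Lemma \ref{l:G}, and the scaling from Cauchy's theorem. It suffices to check \eqref{Xi1} for $\tau=1$. For $x\ge1$ it follows from the decay of $G$. For $x\le1$ it follows from $|G(z)-z|\le C|z|^2$ and $\int_{\mathcal C}e^\lambda\lambda^{k-1}d\lambda=0$. Finally,
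\[
\int_0^\infty\frac{\p_\tau\Xi}{x^2}dx=-\frac1{2\tau}\int_0^\infty\Big(\frac{\mathcal X}z\Big)'dz=\frac1{2\tau},\qquad\int_0^\infty\p_\tau\Xi\,dx=-\int_0^\infty z^2\mathcal X''''dz=2\mathcal X'(0)=2 .\qedhere
\]
\end{proof}

\end{document}
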